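\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Approximate counting up to the local lemma threshold\\ for constraints that cannot be halved}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For constraint satisfaction problems with degree $\Delta$ and violation probability $p$, solutions can be found when $p\Delta\lesssim 1$, while approximate counting requires $p\Delta^2\lesssim 1$ in the worst case. We ask which constraints are responsible for the square.

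We prove a counting local lemma for arbitrary constraints of fixed arity in which the square is needed only for forbidden assignments that contain two disjoint ``heavy'' parts. All other forbidden assignments need only the condition for existence, up to logarithmic factors. It follows that, if $\delta$ bounds the violation probability after any half of the variables of a constraint are fixed, then the computational threshold is $\Delta\approx\max\{p^{-1/2},\delta^{-1}\}$. For almost all sufficiently dense constraints over a large domain, the thresholds for searching and for counting therefore agree up to logarithmic factors, with no assumption on how the constraints overlap. The proof decomposes two independent solutions into small blocks that can be exchanged freely.
\end{abstract}

\maketitle

\section{Introduction}

Consider a constraint satisfaction problem (CSP) in which each constraint has at most $k$ variables, each variable lies in at most $\Delta$ constraints, and a uniformly random assignment violates each constraint with probability at most $p$. We treat $k$ and $\Delta$ as constants. In informal statements, $\lesssim$ and $\approx$ hide logarithms and factors depending on $k$. The Lov\'asz local lemma \cite{EL75} gives a solution when $p\Delta\lesssim1$, and the algorithm of Moser and Tardos \cite{MT10} finds one.

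Approximate counting can be much harder. Bez\'akov\'a et al.\ \cite{BGGGS19} showed that it is $\NP$-hard for monotone CNF formulas once $p\Delta^2$ exceeds a constant. Galanis, Guo and Wang \cite{GGW21} showed that counting $q$-colourings of $K$-uniform hypergraphs is hard for $\Delta\ge5q^{K/2}$, when $q,K\geq4$ are even. On the algorithmic side, a line of work running from Moitra \cite{Moi19} to Wang and Yin \cite{WY24} recently led to the theorem of Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26}, which gives efficient counting and sampling whenever $p\Delta^2\lesssim1$; see also \cite{Ach26,JMP26}. So the worst case among constraints with a given $p$ is understood.

This leaves the threshold of a given constraint anywhere between $p^{-1/2}$ and $p^{-1}$. The algorithms we know of that pass $p^{-1/2}$ treat particular constraints, or particular hypergraphs such as simple\footnote{A hypergraph is \emph{simple} if two hyperedges share at most one vertex.} ones \cite{HSZ19,FGW22}. Both hardness results above come from one construction, which cuts each constraint into two halves and shares each half among many constraints. Our aim is to show that constraints which resist this construction do not lose the square, whatever the hypergraph.

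For a constraint on $k$ variables, let $p_j$ be its largest violation probability conditional on the values of any $j$ of its variables. Then $p_0\le p_1\le\dots\le p_k$. Our first result locates the threshold in terms of $p_0$ and $p_{\lfloor k/2\rfloor}$. An FPRAS is a fully polynomial-time randomised approximation scheme for the number of solutions.

\begin{theorem}\label{thm:threshold}
For every $k\ge2$ there is $c_k>0$ such that the following holds. Let $\Delta\ge3$, $0<p\le\delta\le1/2$ and $\theta=\min\{\sqrt p,\delta\}$. Consider CSPs of maximum degree at most $\Delta$ in which every constraint has exactly $k$ variables, $p_0\le p$ and $p_{\lfloor k/2\rfloor}\le\delta$.
\begin{itemize}
\item[(a)] If $\Delta\theta\le c_k/(\ln\Delta)^{k-1}$, there is an FPRAS.
\item[(b)] If $\Delta\theta\ge6$, there is no FPRAS unless $\NP=\RP$.
\end{itemize}
\end{theorem}

Part (a) comes from a criterion for individual instances, which is our main contribution. Each variable $v\in V$ has a finite domain $Q_v$, and $n=|V|$. A partial assignment $\sigma$ has domain $\dom\sigma\subseteq V$, size $|\sigma|=|\dom\sigma|$ and probability $\pi(\sigma)=\prod_{v\in\dom\sigma}|Q_v|^{-1}$. We write $\sigma\subseteq\tau$ if $\tau$ extends $\sigma$. A \emph{violation} is an assignment to the (non-empty) scope of a constraint that the constraint forbids. The input lists the set $\cB$ of all violations. For any set $\cA$ of partial assignments, put
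\[
w_\cA(v)=\sum_{\alpha\in\cA:\,v\in\dom\alpha}\pi(\alpha),\qquad
w_\cA(\sigma)=\sum_{\alpha\in\cA:\,\alpha\supseteq\sigma}\frac{\pi(\alpha)}{\pi(\sigma)}.
\]
Thus $w_\cB(\sigma)$ is the expected number of violations that extend $\sigma$ and occur, given that $\sigma$ occurs. Given $\eps>0$, call a non-empty $\sigma$ \emph{heavy} if $w_\cB(\sigma)>\eps$. Call a violation \emph{split} if it contains two heavy assignments with disjoint domains, and let $\cS$ be the set of split violations.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is $c_k>0$ such that the following holds. Let $\Delta\ge3$ and $\eps=c_k/(\ln\Delta)^{k-1}$. Consider CSPs of arity at most $k$ and maximum degree at most $\Delta$ that satisfy
\begin{equation}\label{eq:condition}
w_\cB(v)\le\eps\quad\text{and}\quad w_\cS(v)\le\eps/\Delta\qquad\text{for all }v\in V.
\end{equation}
Then there is an FPRAS. Moreover, a uniform solution can be sampled within total variation distance $\eta$ in time polynomial in the input size and $1/\eta$.
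\end{theorem}

The first inequality in \eqref{eq:condition} is of the form $p\Delta\lesssim1$. The second is of the form $p\Delta^2\lesssim1$, but it applies only to split violations. For most constraints there are none, and we obtain a threshold for each such constraint separately.

For $B\subseteq[q]^k$, let $\mathrm{CSP}(B,\Delta)$ be the class of instances with domain $[q]$ and maximum degree at most $\Delta$ in which each constraint has $k$ distinct variables and forbids $\{x:(g_1(x_1),\dots,g_k(x_k))\in B\}$. The permutations $g_i$ of $[q]$ may depend on the constraint.

\begin{theorem}\label{thm:typical}
Let $k\geq 2$ and $\Delta\geq3$. Let $B\subseteq[q]^k$ have density $p>0$, $p_{\lfloor k/2\rfloor}\le2p$ and $p_{k-1}\le1/24$.
\begin{itemize}
\item[(a)] If $p\Delta\le c_k/(2(\ln\Delta)^{k-1})$, there is an FPRAS for $\mathrm{CSP}(B,\Delta)$.
\item[(b)] If $p\Delta\ge12k\ln q$, it is $\NP$-hard even to decide satisfiability in $\mathrm{CSP}(B,\Delta)$.
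\end{itemize}
If $B$ contains each tuple independently with probability $\rho$, where $100k\,q^{-\lceil k/2\rceil}\ln q\le\rho\le1/100$, then the hypotheses hold with probability tending to $1$ as $q\to\infty$.
\end{theorem}

An explicit example is a Reed--Solomon code of length $k$ and dimension $r$, where $\lfloor k/2\rfloor\le r<k$ and $q\ge\max\{k,24\}$. Its threshold is $\Delta\approx q^{k-r}$, the square of what $p\Delta^2\lesssim1$ gives. Hypergraph colourings illustrate the criterion too.

\begin{corollary}\label{cor:colourings}
For every $K\ge2$ there is $c>0$ such that, for $\Delta\geq 3$, there is an FPRAS for proper $q$-colourings of $K$-uniform hypergraphs of maximum degree at most $\Delta$ if $\Delta(\ln\Delta)^{K-1}\le cq^{\lceil K/2\rceil}$. For simple hypergraphs it suffices that $\Delta(\ln\Delta)^{K-1}\le cq^{K-1}$.
\end{corollary}

We add three comments on these results.
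\begin{itemize}
\item Theorem~\ref{thm:main} is tight up to the value of $\eps$. For $\Delta\ge12$, the hard instances of Theorem~\ref{thm:threshold}(b) with $\theta=6/\Delta$ have $w_\cB(v)\le36/\Delta$ and $w_\cB(\sigma)\le6$ for all $v$ and all non-empty $\sigma$. So neither the factor $1/\Delta$ nor the meaning of ``heavy'' can be relaxed by more than logarithms.
\item For fixed $K\ge4$, Corollary~\ref{cor:colourings} matches the exponent of $q$ in \cite[Theorem~1.1]{GGW21} for even $K$, and in \cite[Theorem~2.4]{GGW21} for simple hypergraphs. For odd $K$ and large $q$, it shows that hardness does not start at $q^{K/2}$ unless $\NP=\RP$.
\item The results are meant for fixed arity and large domains. The constant $c_k$ is very small, and the exponent of our running time depends on $k$ and $\Delta$. Where $p\Delta^2\lesssim1$ holds, the algorithms of \cite{LWYZZ26} are faster and lose no logarithms.
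\end{itemize}

To prove Theorem~\ref{thm:main}, we take two independent uniform solutions $X,Y$ and partition the variables into small blocks on which $X$ and $Y$ can be exchanged. This is a form of disagreement percolation \cite{vdB93}. Small blocks give a weak Poincar\'e inequality for a block dynamics. For that step we use the hypercube argument of Galanis and \v{S}tefankovi\v{c} \cite{GS26}; see also \cite{HLY26}. Constraints are then inserted one at a time, as in \cite{WY24}.

The work lies in choosing the blocks. The obvious rule joins the variables of every violation that can be assembled from values of $X$ and $Y$. This can percolate, because one heavy assignment may take part in a great many violations. We instead declare an assignment \emph{dead} if it has many well-spread ways of being completed to a violation, and we join only minimal dead assignments. This resembles codegree reduction in hypergraph colouring \cite{CM15}. Dead assignments are not forbidden, so we must show that solutions rarely contain them. The definition of a split violation is used twice. It makes the completions of a dead assignment light enough to occur with nearly their nominal probability, and it prevents two consecutive steps along a path from both being heavy.

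We do not determine the threshold of every constraint. Condition \eqref{eq:condition} can fail because of a violation with two heavy parts, one of which is so heavy that it seldom occurs. It remains open to handle such nested suppression in general, and to remove the logarithms.

\section{Hardness for finding and counting solutions}

Both hardness results are short reductions. The first needs a gadget that simulates an edge in graph $3$-colouring.

\begin{lemma}\label{lem:gadget}
Let $B\subseteq[q]^k$ have density $p>0$ and $p_{k-1}\le1/24$. Some instance of $\mathrm{CSP}(B,\lceil 2k\ln q/p\rceil)$ on $k$ variables has solution set
$W=\{(a,b,1,\dots,1):a,b\in[3],\ a\ne b\}$.
\end{lemma}
\begin{proof}
Since $B$ is non-empty, $q\ge24$. Choose $g=(g_1,\dots,g_k)$ uniformly at random and fix $x\notin W$. Then $\Prob(gx\in B)=p$. Any $y\in W$ differs from $x$ in some coordinate $i$. Given $gx$ and the other coordinates of $gy$, the value $g_i(y_i)$ is uniform on $q-1$ elements. Hence
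\[\Prob(gy\in B\mid gx\in B)\le p_{k-1}\,q/(q-1)\le1/16 .\]
As $|W|=6$, with probability at least $p/2$ the constraint given by $g$ forbids $x$ and allows all of $W$.

Take $r=\lceil2k\ln q/p\rceil$ independent choices of $g$, and discard those that forbid a member of $W$. The expected number of $x\notin W$ that remain allowed is at most $q^k(1-p/2)^r<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}(b)]
It is $\NP$-hard to decide $3$-colourability of graphs of maximum degree $4$ \cite{GJS76}. Replace each edge by the gadget of Lemma~\ref{lem:gadget}, with $k-2$ private variables. The result is satisfiable if and only if the graph is $3$-colourable. Its degrees are at most $4\lceil2k\ln q/p\rceil\le12k\ln q/p$.
\end{proof}

The second reduction is the halving construction of \cite{BGGGS19,GGW21}. We use the theorem of \cite{SS14,GSV16}: for $\Delta\ge3$ and $\lambda>\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$, there is no FPRAS for $\sum_I\lambda^{|I|}$, summed over the independent sets of a graph of maximum degree $\Delta$, unless $\NP=\RP$.

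\begin{proof}[Proof of Theorem~\ref{thm:threshold}(b)]
Let $h=\lfloor k/2\rfloor$ and $q=\lceil1/\theta\rceil\ge2$. Replace each vertex of a graph by $h$ variables over $\mathbb Z_q$, and call the vertex occupied if they sum to zero. For each edge, forbid both ends from being occupied. If $k$ is odd, pad the constraint with a private variable. Then $p_0=q^{-2}\le p$ and $p_h=q^{-1}\le\delta$. The number of solutions is an explicit multiple of $\sum_I\lambda^{|I|}$ with $\lambda=1/(q-1)>\theta$. Finally $(\Delta-2)\theta\ge5$, so $\lambda>4/(\Delta-2)\ge\lambda_c(\Delta)$.
\end{proof}

\section{Refined algorithm for approximate counting}

In this section we derive Theorem~\ref{thm:main} from a structural statement, Lemma~\ref{lem:blocks}. We assume \eqref{eq:condition} from now on. The constant $c_k$ is fixed in Section~\ref{sec:blocks}, and will ensure $\eps\le1/(8k)$.

Let $\Prob$ be the uniform product distribution and $\mu$ the uniform distribution on solutions. We identify a partial assignment with the event that it occurs. For a family $\cF$ of events, $\overline\cF$ is the event that none of them occurs, and $\cF_U$ is the subfamily involving no variable of $U\subseteq V$. The following is a standard consequence of the local lemma (cf.\ \cite{HSS11}), proved in Section~\ref{sec:uniform}.

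\begin{lemma}\label{lem:uniform}
Let $\cF$ be a finite family of events. Suppose each is determined by between $1$ and $k$ variables, and possibly by an independent coin that no other member uses. Suppose the members involving any given variable have total probability at most $1/(8k)$. Then $\Prob(\overline\cF)>0$. If $E$ is determined by the variables in $U$ and by coins not used in $\cF$, and $G$ is determined by the variables outside $U$, then
\[
\Prob(E\cap G\mid\overline\cF)\le\Big(1-\frac1{4k}\Big)^{-|U|}\,\Prob(E)\,\Prob(G\mid\overline{\cF_U}).
\]
The first factor is at most $2^{|U|}$, and at most $4/3$ when $|U|\le k$.
\end{lemma}

Let $N[v]$ consist of $v$ and all variables that share a constraint with it, so $|N[v]|\le k\Delta$. A set of variables is \emph{connected} if it is connected under this adjacency.

\begin{lemma}\label{lem:blocks}
There are $M=M(k,\Delta)$ and a rule that assigns to every pair $(X,Y)$ of solutions a partition of $V$ into connected \emph{blocks}, with the following properties.
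\begin{itemize}
\item[(a)] Exchanging $X$ and $Y$ on any union of blocks gives a pair of solutions with the same blocks.
\item[(b)] If $X,Y$ are independent samples from $\mu$, the block $C(v)$ containing $v$ satisfies $\Prob(|C(v)|>m)\le4e^{-m/M}$ for all $v$ and $m$.
\end{itemize}
\end{lemma}

The algorithm never computes the blocks. They serve only to prove that a simple chain mixes from a warm start.

\begin{lemma}\label{lem:mixing}
For $0<\xi\le1/8$ there is a Markov kernel $\mathsf K$ on the solutions, with stationary distribution $\mu$, such that $\|\nu\mathsf K-\mu\|_{\mathrm{TV}}\le\xi$ for every distribution $\nu\le\mu/\xi$. It can be simulated in time polynomial in the input size and $1/\xi$.
\end{lemma}
\begin{proof}
Put $m=\lceil M\ln(4n/\xi^4)\rceil$, and let $\mathsf P$ be the following chain. With probability $1/2$, do nothing. Otherwise start at a uniform variable and take $2m$ steps, each from the current variable $u$ to a uniform member of $N[u]$. Let $C$ be the set of visited variables. Propose uniform new values on $C$, and accept if the result is a solution.

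The chain is lazy and symmetric. By traversing a spanning tree, we see that each connected $C$ with $|C|\le m$ is chosen with probability at least $n^{-1}(k\Delta)^{-2m}$. Write $x^{C\leftarrow y}$ for $x$ with the values of $y$ substituted on $C$, and put
\[
D_C(f)=\sum_x\mu(x)\sum_{y}\pi(y)\big(f(x)-f(x^{C\leftarrow y})\big)^2,
\]
where $y$ ranges over the assignments to $C$ for which $x^{C\leftarrow y}$ is a solution. The Dirichlet form $\cE$ of $\mathsf P$ then satisfies
\begin{equation}\label{eq:dirichlet}
\sum_{C\text{ connected},\,|C|\le m}D_C(f)\le4n(k\Delta)^{2m}\,\cE(f).
\end{equation}

Draw $X,Y$ independently from $\mu$, and exchange them on each block independently with probability $1/2$. By Lemma~\ref{lem:blocks}(a) this is a symmetric kernel on pairs of solutions, so it preserves $\mu\otimes\mu$. For a function $g$ on $\{0,1\}^r$ and uniform $s$, Fourier expansion gives
\[\Ex\big(g(s)-g(s\oplus\mathbf 1)\big)^2\le\sum_{i}\Ex\big(g(s)-g(s\oplus e_i)\big)^2.\]
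We apply this to $f$ of the first solution, as a function of which blocks are exchanged, and obtain
\[
2\Var_\mu f=\Ex\big(f(X)-f(Y)\big)^2\le\Ex\sum_{\text{blocks }C}\big(f(X)-f(X^{C\leftarrow Y})\big)^2 .
\]
When $C$ is a block, $X^{C\leftarrow Y}$ is a solution. By Lemma~\ref{lem:uniform}, a fixed $C$ with $|C|\le m$ therefore contributes at most $2^mD_C(f)$. By Lemma~\ref{lem:blocks}(b), the expected number of larger blocks is at most $4ne^{-m/M}\le\xi^4$. With \eqref{eq:dirichlet}, every $f$ with values in $[0,1/\xi]$ satisfies
\begin{equation}\label{eq:poincare}
\Var_\mu f\le\Lambda\,\cE(f)+\xi^2/2,\qquad\text{where }\Lambda=2^{m+1}n(k\Delta)^{2m}.
\end{equation}

Let $f_t$ be the density of $\nu\mathsf P^t$ with respect to $\mu$. It takes values in $[0,1/\xi]$. Since $\mathsf P$ is lazy and reversible, $\Var f_{t+1}\le\Var f_t-\cE(f_t)$. So \eqref{eq:poincare} gives $\Var f_t\le\xi^{-2}e^{-t/\Lambda}+\xi^2/2$. For $t=\lceil\Lambda\ln(2/\xi^4)\rceil$ this is at most $\xi^2$, and we take $\mathsf K=\mathsf P^t$. For fixed $k$ and $\Delta$, $t$ is polynomial in $n/\xi$.
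\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
List the constraints as $a_1,\dots,a_N$, and let $\mu_i$ be uniform on the solutions of the first $i$. Deleting constraints can only shrink $\cB$, the set of heavy assignments and $\cS$. So each of these instances satisfies \eqref{eq:condition} and has a kernel $\mathsf K_i$ as in Lemma~\ref{lem:mixing}. By Lemma~\ref{lem:uniform}, $a_i$ is violated under $\mu_{i-1}$ with probability at most $4\eps/3\le1/4$.

We turn a sample $X_1$ from $\mu_{i-1}$ into an approximate sample from $\mu_i$. Let $J=\lceil\log_2(1/\xi)\rceil$, and generate $X_2,\dots,X_J$ by applying $\mathsf K_{i-1}$ repeatedly. Take the first $X_j$ that satisfies $a_i$ and apply $\mathsf K_i$ to it. Abort if there is none.

Let $F_j$ be the event that $X_1,\dots,X_j$ all violate $a_i$. If $\Prob(F_j)\ge\xi$, then the law of $X_j$ given $F_j$ is at most $\mu_{i-1}/\xi$. In that case $\Prob(F_{j+1})\le(1/4+\xi)\Prob(F_j)\le\Prob(F_j)/2$. Hence we abort with probability at most $\xi$. Otherwise the selected assignment has conditional law at most $2J\mu_i\le\mu_i/\xi$. So the output is within distance $2\xi$ of $\mu_i$.

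We start from $\mu_0=\Prob$. The errors of the $N$ stages add up, so $\xi=\min\{1/8,\eta/(2N)\}$ gives the sampler. The number of solutions is $\prod_v|Q_v|\cdot\prod_i\mu_{i-1}(a_i\text{ is satisfied})$, and each of the last $N$ factors is at least $3/4$. Estimating them by sampling gives an FPRAS, as in \cite{JVV86}.
\end{proof}

\section{Analysis of the blocks}\label{sec:blocks}

It remains to prove Lemma~\ref{lem:blocks}. We first fix the constants. Let $\beta=2^{-k-3}/k$, and let $\kappa\in(0,\beta]$ be a constant depending only on $k$, to be specified in Section~\ref{sec:size}. Choose $A=A(k)\ge2^k$ so that $3^{7-A\beta/2}\le\kappa$, and put $T=A\ln\Delta$ and $c_k=\kappa/A^{k-1}$. Then
\begin{equation}\label{eq:constants}
\eps\le\beta,\qquad\eps T^{k-1}\le\kappa,\qquad\Delta^7e^{-\beta T/2}\le\kappa .
\end{equation}

\subsection{Dead assignments}

Let $\cB_0=\cB\setminus\cS$ be the set of unsplit violations. We define \emph{dead} assignments of sizes $k,k-1,\dots,1$, in this order. Let $\cL(\tau)$ be the set of dead $\rho\supsetneq\tau$ for which there is no dead $\rho'$ with $\tau\subsetneq\rho'\subsetneq\rho$. Then $\tau$ is dead if
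\[
\tau\in\cB_0\qquad\text{or}\qquad w_{\cL(\tau)}(\tau)\ge T^{k-|\tau|}.
\]
Let $\cM$ be the set of dead assignments that are minimal under inclusion.

\begin{lemma}\label{lem:dead}
The following hold for every variable $v$ and every non-empty $\sigma$.
\begin{itemize}
\item[(a)] Every dead $\tau$ has $w_{\cB_0}(\tau)\ge1$. In particular it is heavy and lies in an unsplit violation, so it does not contain two heavy assignments with disjoint domains.
\item[(b)] $w_\cM(v)\le2^k\eps$ and $w_\cM(\sigma)\le2^kw_\cB(\sigma)$.
\item[(c)] $w_\cM(\sigma)\le T^{k-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) This is clear for $\tau\in\cB_0$. Otherwise $|\tau|<k$, and we use downward induction on $|\tau|$. A violation contains at most $2^k$ members of $\cL(\tau)$, so
\[
w_{\cB_0}(\tau)\ge2^{-k}\sum_{\rho\in\cL(\tau)}\frac{\pi(\rho)}{\pi(\tau)}\,w_{\cB_0}(\rho)\ge2^{-k}T\ge1 .
\]

(b) By (a), each $\tau\in\cM$ satisfies $\pi(\tau)\le\sum_{\alpha\in\cB:\alpha\supseteq\tau}\pi(\alpha)$. Sum this over the relevant $\tau$. Each $\alpha$ is counted at most $2^k$ times.

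(c) If $\sigma$ is dead, the only member of $\cM$ that can contain it is $\sigma$ itself. If $\sigma$ is not dead, every member of $\cM$ containing it lies in $\cL(\sigma)$, and $w_{\cL(\sigma)}(\sigma)\le T^{k-1}$.
\end{proof}

For a dead $\tau\notin\cB_0$, the \emph{remainders} of $\tau$ are the members of $\cR(\tau)=\{\rho\setminus\tau:\rho\in\cL(\tau)\}$. The next lemma says that some remainder almost always occurs, even after conditioning on constraints. It is proved in Section~\ref{sec:suppress}.

\begin{lemma}\label{lem:suppress}
Let $\tau_1,\dots,\tau_b$ be dead assignments outside $\cB_0$ such that no variable appears in remainders of two of them. For every $\cB'\subseteq\cB$,
\[
\Prob\big(\text{no remainder of any }\tau_i\text{ occurs}\mid\overline{\cB'}\big)\le e^{-b\beta T/2}.
\]
\end{lemma}

\subsection{Exchanging blocks}

Fix solutions $X,Y$. An assignment $\alpha$ is a \emph{mixture} if $\alpha(v)\in\{X(v),Y(v)\}$ for all $v\in\dom\alpha$. We define three types of \emph{links}, each a set of variables.
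\begin{itemize}
\item Type M: $\dom\alpha$, where $\alpha\in\cM$ is a mixture.
\item Type S: $\dom\alpha$, where $\alpha\in\cS$ is a mixture.
\item Type D: $N[u]$, where $u$ is in the domain of a dead assignment contained in $X$ or in $Y$.
\end{itemize}
The blocks are the connected components of the hypergraph on $V$ formed by the links. By Lemma~\ref{lem:dead}(a), the domain of a dead assignment lies in a scope. So every link, and hence every block, is connected.

\begin{proof}[Proof of Lemma~\ref{lem:blocks}(a)]
Let $(X',Y')$ be the pair after the exchange. It has the same mixtures as $(X,Y)$, and so the same links of types M and S. If the domain of an assignment lies inside one block, then the assignment is contained in $X$ or $Y$ if and only if it is contained in $X'$ or $Y'$.

We claim that this equivalence holds for every dead $\rho$. If $\rho$ is contained in $X$ or $Y$, then $\dom\rho$ lies in a link of type D, and we are done. Suppose $\rho$ is contained in $X'$ or $Y'$, and choose $\tau\in\cM$ with $\tau\subseteq\rho$. Then $\dom\tau$ is a link of type M, so $\tau$ is contained in $X$ or $Y$. Hence $N[u]$ is a link for $u\in\dom\tau$. It contains $\dom\rho$, which proves the claim. Thus the links of type D are unchanged too.

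A violation contained in $X'$ or $Y'$ would either be dead or be a split mixture. In both cases it would be contained in $X$ or $Y$, which is impossible.
\end{proof}

\subsection{Blocks are small}\label{sec:size}

We bound the moments of $|C(v)|$ by a tree-graph argument in the style of Aizenman and Newman \cite{AN84}. As with the $2$-trees of Alon \cite{Alo91}, we ignore some links in order to make others independent.

\begin{proof}[Proof of Lemma~\ref{lem:blocks}(b)]
Fix one type for each link. To every tuple $(u_1,\dots,u_j)\in C(v)^j$ we attach a \emph{record}, and we then bound the expected number of records.

\smallskip\noindent\emph{Chains.}
Start with $H=\{v\}$ and treat $u_1,\dots,u_j$ in turn. If $u_i\in H$, its chain is empty. Otherwise take a shortest chain of links $L_1,\dots,L_r$ such that $L_1$ meets $H$, consecutive links meet, and $u_i\in L_r$. By minimality, $L_2,\dots,L_r$ avoid $H$, and non-consecutive links are disjoint. Then add the variables of the chain to $H$.

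Each link of a chain is either \emph{used} or \emph{skipped}, as follows.
\begin{enumerate}
\item Skip $L_1$.
\item Use a maximal set of pairwise non-consecutive links of type D among $L_2,\dots,L_r$, and skip their neighbours. This decides every link of type D.
\item Scan the undecided links from right to left. On reaching one of type S, use it and skip its predecessor.
\item Use all remaining links. They have type M.
\end{enumerate}

\smallskip\noindent\emph{Records.}
The record contains each $u_i$, and the following data for its chain.
\begin{itemize}
\item For a skipped link, it contains the set, and whether its type is D.
\item For a used link $L_s$ of type M or S, it contains the mixture $\alpha_s$ and, for each variable, one of $X,Y$ that takes this value.
\item For a used link $N[u]$ of type D, it contains $u$, one of $X,Y$, and an assignment $\rho$ that is maximal among the dead assignments contained in this solution with $u\in\dom\rho$.
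\end{itemize}
In the last case $\rho\notin\cB_0$, since a solution contains no violation. By maximality, no remainder of $\rho$ occurs in that solution. The variables of $\rho$ and of all its remainders lie in $N[u]$.

Thus a record prescribes some \emph{entries}, each consisting of a variable, one of the two solutions and a value. It also asserts that certain remainders are absent. A used link of type D is disjoint from all other used links, in all chains. So the variables of its remainders carry no prescribed entry and appear in no other link's remainders. We apply Lemma~\ref{lem:uniform} and then Lemma~\ref{lem:suppress} to $X$ and to $Y$. This shows that all assertions of a given record hold with probability at most
\begin{equation}\label{eq:record}
\prod_{\text{entries}}\frac{2}{|Q_u|}\ \cdot\prod_{\text{used links of type D}}e^{-\beta T/2},
\end{equation}
where $u$ is the variable of the entry, and each distinct entry is counted once.

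\smallskip\noindent\emph{The weight of one link.}
Entries can be shared only by consecutive used links of one chain, and the later link then has type M. For a used link $L_s$ of type M, let $\sigma_s\subseteq\alpha_s$ consist of the entries that it shares with $L_{s-1}$. Call $L_s$ \emph{heavy} if $\sigma_s$ is non-empty and heavy, and \emph{light} otherwise.

Two consecutive links $L_s,L_{s+1}$ cannot both be heavy. Indeed, $\sigma_s$ and $\sigma_{s+1}$ are both contained in the dead assignment $\alpha_s$. Their domains lie in the disjoint sets $L_{s-1}$ and $L_{s+1}$, so Lemma~\ref{lem:dead}(a) applies.

Each link now has one of six labels: skipped of type D, otherwise skipped, used D, used S, light, or heavy. Fix the labels and all data preceding $L_s$. We sum, over the possible data for $L_s$, the new factors that it contributes to \eqref{eq:record}. Write $\ell=|L_{s-1}|$, or $\ell=|H|$ if $s=1$. There is a constant $\Gamma\ge1$, depending only on $k$, such that this sum is at most
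\[
\begin{array}{c|c|c|c|c}
\text{skipped}&\text{used D}&\text{used S}&\text{light}&\text{heavy}\\ \hline
\Gamma\ell\Delta&\Gamma\ell\Delta^2e^{-\beta T/2}&\Gamma\ell\eps/\Delta&\Gamma\ell\eps&\Gamma T^{k-1}
\end{array}
\]
To verify this, let $\Gamma$ absorb the factors $2$ in \eqref{eq:record}, the choices between $X$ and $Y$, and the at most $2^k$ choices of $\sigma_s$.
\begin{itemize}
\item A given variable lies in at most $2^k\Delta$ subsets of scopes and at most $k\Delta$ sets $N[u]$. This gives the bound for skipped links.
\item For a used link of type D there are at most $\ell k\Delta$ choices of $u$ and $2^k\Delta$ choices of $\dom\rho$. The sum of $\pi(\rho)$ over a fixed domain is at most $1$.
\item A used link of type S has a skipped predecessor, so all its entries are new. It contains one of $\ell$ given variables, and we apply the second inequality in \eqref{eq:condition}.
\item For a light link with $\sigma_s$ empty, the same argument applies with the first bound of Lemma~\ref{lem:dead}(b). If $\sigma_s$ is non-empty, the sum over $\alpha_s$ is at most $w_\cM(\sigma_s)\le2^k\eps$.
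\item For a heavy link, the sum over $\alpha_s$ is at most $w_\cM(\sigma_s)\le T^{k-1}$ by Lemma~\ref{lem:dead}(c).
\end{itemize}

\smallskip\noindent\emph{The weight of one chain.}
Suppose a chain of length $r\ge1$ has $b$ used links of type D, $n_S$ used links of type S, $n_L$ light links and $n_H$ heavy links. At most $1+2b+n_S$ links are skipped. The predecessor of a heavy link is light or is a used link of type S, so $n_H\le n_L+n_S$. Therefore $r\le1+3(b+n_S+n_L)$.

At most $1+3b$ links have type D. These have size at most $k\Delta$, and the others have size at most $k$. Multiplying the bounds in the table and using \eqref{eq:constants}, we find that the total weight for a fixed sequence of labels is at most
\[
|H|\,(k\Gamma)^r\Delta^2\big(\Delta^7e^{-\beta T/2}\big)^b\big(\eps T^{k-1}\big)^{n_S+n_L}\le|H|\,(k\Gamma)^r\Delta^2\kappa^{(r-1)/3}.
\]
There are at most $6^r$ sequences of labels and at most $k\Delta$ choices of $u_i\in L_r$. Now set $\kappa=\min\{\beta,(24k\Gamma)^{-3}\}$, which is legitimate because $\Gamma$ depends only on $k$. The chains of length $r$, together with the choice of $u_i$, then have total weight at most
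\[M_0|H|\,4^{-r},\qquad\text{where }M_0=24k^2\Gamma\Delta^3 .\]
This also holds for $r=0$, where there are $|H|$ choices of $u_i$.

\smallskip\noindent\emph{Moments.}
Let the chains have lengths $r_1,\dots,r_j$, with sum $R$. Then $|H|\le k\Delta(1+R)$ at all times. Distinct tuples have distinct records, so
\[
\Ex|C(v)|^j\le\sum_{r_1,\dots,r_j\ge0}\big(M_0k\Delta(1+R)\big)^j4^{-R}.
\]
Since $(1+R)^j\le j!\,2^{1+R}/(\ln2)^j$ and $\sum2^{-R}=2^j$, the right-hand side is at most $2\,j!\,(M/2)^j$, where $M=4M_0k\Delta/\ln2$. Hence $\Ex e^{|C(v)|/M}\le4$, and Markov's inequality finishes the proof.
\end{proof}

\section{Remaining proofs}

\subsection{Proof of Lemma~\ref{lem:uniform}}\label{sec:uniform}

We use the local lemma in the following form \cite[Lemma~5.1.1 and its proof]{AS16}. Suppose that numbers $x(F)\in[0,1)$ satisfy $\Prob(F)\le x(F)\prod(1-x(F'))$ for every $F\in\cF$, where the product is over the other members that share a variable with $F$. Then $\Prob(\overline\cF)>0$, and $\Prob(F\mid\overline{\cF'})\le x(F)$ whenever $\cF'\subseteq\cF\setminus\{F\}$.

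Take $x(F)=2\Prob(F)$. The product of $1-x(F')$ over the members involving one given variable is at least $1-1/(4k)$, so the hypothesis holds. Adding the members of $\cF\setminus\cF_U$ one at a time gives $\Prob(\overline\cF)\ge(1-1/(4k))^{|U|}\Prob(\overline{\cF_U})$. On the other hand, $E$ is independent of $G\cap\overline{\cF_U}$, so $\Prob(E\cap G\cap\overline\cF)\le\Prob(E)\Prob(G\cap\overline{\cF_U})$. Dividing gives the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:suppress}}\label{sec:suppress}

Fix $\tau=\tau_i$ and put $t=T^{k-|\tau|-1}\ge1$. We need three facts about $\cR=\cR(\tau)$.
\begin{itemize}
\item[(i)] $\sum_{\sigma\in\cR}\pi(\sigma)\ge tT$. This holds because $\tau$ is dead and $\tau\notin\cB_0$.
\item[(ii)] $w_\cR(\sigma')\le t$ for every non-empty $\sigma'$, and so, by averaging, $w_\cR(v)\le t$ for every $v$. Indeed, $\cR$ is an antichain, so $w_\cR(\sigma')=1$ if $\sigma'\in\cR$. If $\sigma'$ is properly contained in a remainder, then $\tau\cup\sigma'$ is not dead, and each member of $\cL(\tau)$ containing it lies in $\cL(\tau\cup\sigma')$. Hence $w_\cR(\sigma')<T^{k-|\tau\cup\sigma'|}\le t$. In all other cases $w_\cR(\sigma')=0$.
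\item[(iii)] If $\sigma'$ is a non-empty part of a remainder $\sigma$, then $w_\cB(\sigma')\le\eps$. Otherwise the dead assignment $\tau\cup\sigma$ would contain the heavy assignments $\tau$ and $\sigma'$, contrary to Lemma~\ref{lem:dead}(a).
\end{itemize}

Give each $\sigma\in\cR$ an independent coin with success probability $\beta/t$. Let $E_\sigma$ be the event that $\sigma$ occurs and its coin succeeds. Do this for every $\tau_i$. By (ii) and the disjointness hypothesis, the events $E_\sigma$ and the members of $\cB'$ have total probability at most $\beta+\eps\le1/(8k)$ at each variable. So Lemma~\ref{lem:uniform} applies to every subfamily of them.

Order the events $E_\sigma$ arbitrarily. Fix one of them, let $\cF$ consist of $\cB'$ and the earlier ones, and let $U=\dom\sigma$. Since $E_\sigma$ is independent of $\overline{\cF_U}$ and $\Prob(\overline\cF)\le\Prob(\overline{\cF_U})$,
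\[
\Prob(E_\sigma\mid\overline\cF)\ge\Prob(E_\sigma)\Big(1-\sum_{F\in\cF\setminus\cF_U}\Prob\big(F\mid E_\sigma\cap\overline{\cF_U}\big)\Big).
\]
Given $\sigma$, each such $F$ is determined by at most $k$ variables outside $U$ and possibly its own coin. By Lemma~\ref{lem:uniform} for the family $\cF_U$, its term is at most $\frac43\Prob(F\mid\sigma)$. This vanishes unless the assignment underlying $F$ agrees with $\sigma$ on their common variables.

Group the other terms by this common part $\sigma'\subseteq\sigma$, which is non-empty. For each $\sigma'$, the members of $\cB'$ contribute at most $\eps$ to $\sum_F\Prob(F\mid\sigma)$ by (iii), and the coin events contribute at most $\beta$ by (ii). So the sum in the display is at most $\frac43\cdot2^k\cdot2\beta\le1/2$. Thus $\Prob(E_\sigma\mid\overline\cF)\ge\Prob(E_\sigma)/2$.

If no remainder occurs, then no $E_\sigma$ occurs. By the chain rule and (i), this has conditional probability at most $\exp(-\frac12\sum_\sigma\Prob(E_\sigma))\le e^{-b\beta T/2}$.\qed

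\subsection{Proofs of Theorems~\ref{thm:threshold}(a) and~\ref{thm:typical}, and of Corollary~\ref{cor:colourings}}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(a)]
We check \eqref{eq:condition}, given that $\Delta\theta\le\eps$. If $\theta=\sqrt p$, then $w_\cS(v)\le w_\cB(v)\le\Delta p\le\eps/\Delta$. If $\theta=\delta$, then $w_\cB(v)\le\Delta\delta\le\eps$, and every non-empty $\sigma$ with $|\sigma|\le\lfloor k/2\rfloor$ has $w_\cB(\sigma)\le\Delta\delta\le\eps$. One of any two disjoint parts of a violation has size at most $\lfloor k/2\rfloor$, so $\cS$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Part (b) was proved in Section~2. Permuting values does not change the numbers $p_j$, so part (a) is Theorem~\ref{thm:threshold}(a) with $\delta=2p$.

Now let $B$ be random. Fixing at most $\lfloor k/2\rfloor$ coordinates leaves at least $q^{\lceil k/2\rceil}$ tuples. By the Chernoff bound, the density of $B$ among them lies in $[2\rho/3,4\rho/3]$, except with probability at most $2q^{-3k}$. There are at most $(2q)^k$ ways to fix coordinates, so $p>0$ and $p_{\lfloor k/2\rfloor}\le2p$ with probability $1-o(1)$. Similarly, each of the $kq^{k-1}$ axis-parallel lines contains more than $q/24$ members of $B$ with probability $e^{-\Omega(q)}$.
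\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:colourings}]
The colouring constraint has $p_{\lfloor K/2\rfloor}=q^{-\lceil K/2\rceil}$, so the first claim follows from Theorem~\ref{thm:threshold}(a).

Suppose the hypergraph is simple, and take $c\le c_K$. Then $w_\cB(v)\le\Delta q^{1-K}\le\eps$, and the same bound holds for $w_\cB(\sigma)$ when $|\sigma|=1$. If $2\le|\sigma|\le\lfloor K/2\rfloor$, then $\dom\sigma$ lies in at most one hyperedge, so $w_\cB(\sigma)\le1/q$. The hypothesis gives $\Delta\le q^{K-1}$, and for small $c$ it forces $q$ to be large in terms of $K$. Hence $1/q\le c_K/(K\ln q)^{K-1}\le\eps$. So no violation is split, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
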